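\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, times}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\co}{\mathcal{O}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\cv}{\mathcal{V}}
\newcommand{\xx}{\mathcal{X}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\bz}{\mathbf{Z}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\ql}{\mathbf{Q}_{\ell}}
\newcommand{\fq}{\mathbf{F}_{q}}
\newcommand{\varep}{\varepsilon}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\spec}{\mathrm{Spec}\,}

\title{\bf A short proof of the geometric fundamental lemma of Kottwitz}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Kottwitz's geometric fundamental lemma without perverse sheaves, weights or deformations. A Hecke operator and an equivariant parameter generate a Weyl algebra, and the lemma follows because this algebra has no non-zero finite dimensional module.
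\end{abstract}

\section{The main theorem}

Let $k$ be an algebraic closure of a finite field $\fq$ of any characteristic, and let $\ell$ be a prime invertible in $k$. Put $F=k(\!(\varep)\!)$ and $\co=k[\![\varep]\!]$. Let $V=V_{1}\oplus V_{2}$ with $V_{a}=F^{d_{a}}\neq 0$, and let $\gamma=\mathrm{diag}(\gamma_{1},\gamma_{2})$ be a regular semisimple endomorphism of $V$, with $\gamma_{a}\in \mathfrak{gl}_{d_{a}}(\co)$. The algebra $E=F[\gamma]$ is a product of fields $E_{i}=k(\!(z_{i})\!)$ indexed by $I=J_{1}\sqcup J_{2}$, where $F[\gamma_{a}]=\prod_{i\in J_{a}}E_{i}$. We write $\co_{E}=\prod_{i} k[\![z_{i}]\!]$ and $R=\co[\gamma]$.

The \emph{affine Springer fiber} $\xx_{\gamma}$ parametrizes the $\co$-lattices $M\subset V$ with $\gamma M\subset M$. We give it the reduced structure. The group $E^{\times}$ acts on it, and the subgroup $\Lambda=\prod_{i} z_{i}^{\bz}\cong \bz^{I}$ acts freely. Let $\xx_{\gamma}^{0}$ consist of the lattices of index $0$ relative to the standard one, and let $\Lambda^{0}=\{\lambda\mid \sum\lambda_{i}=0\}$. By Kazhdan and Lusztig (\cite{KL}, \S3; see \cite{L1}, th\'eor\`eme 1.2.3), $\xx_{\gamma}$ is a scheme locally of finite type, and it is an \'etale Galois covering of the projective scheme
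$$
Z_{\gamma}=\Lambda\backslash \xx_{\gamma}=\Lambda^{0}\backslash \xx_{\gamma}^{0}.
$$
(These references take $\gamma$ topologically nilpotent. In general one has a product of such cases, one for each eigenvalue of $\gamma$ modulo $\varep$.) The character
$$
\kappa:\Lambda^{0}\to\{\pm1\},\qquad \kappa(\lambda)=(-1)^{\sum_{i\in J_{1}}\lambda_{i}},
$$
gives a rank one $\ql$-local system $\cl$ on $Z_{\gamma}$. The direct sum of lattices embeds $Z_{\gamma_{1}}\times Z_{\gamma_{2}}$ in $Z_{\gamma}$. With $P_{a}$ the characteristic polynomial of $\gamma_{a}$, put
$$
r=\dim_{k}\co[x]/(P_{1},P_{2})=\mathrm{val}\,\mathrm{Res}(P_{1},P_{2}).
$$

\begin{thm}[Geometric fundamental lemma]\label{main}
There is a canonical isomorphism
$$
H^{\bullet-2r}(Z_{\gamma_{1}}\times Z_{\gamma_{2}},\ql)(-r)\xrightarrow{\ \sim\ } H^{\bullet}(Z_{\gamma},\cl).
$$
It commutes with Frobenius when $\gamma$ and $\Lambda$ are defined over $\fq$.
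\end{thm}

This is Kottwitz's conjecture (\cite{L2}, conjecture 1.2) over a finite field, and it is the main theorem of Chen \cite{C2}, who assumes the characteristic large.\footnote{Our $\gamma_{a}$ is the $\gamma_{J_{a}}$ of \cite{C2}. The generators of $\Lambda$ are written there as $\chi(\varep)$, which is our definition when $\gamma$ is split. In general one needs uniformizers, as in \cite{L2}, for $\Lambda$ to be simply transitive on the irreducible components and for the two formulas for $\kappa$ in \cite{C2} to agree.} Its link with the fundamental lemma for unitary groups is described in \cite{L1}, \S1.3--1.4. Laumon \cite{L2} derived it from the purity conjecture of Goresky, Kottwitz and MacPherson \cite{GKM}. Chen derives it from the main theorem of \cite{C1}, which determines all the perverse summands for finite coverings of the compactified Jacobian over a versal deformation. The global analogues of Laumon--Ng\^o \cite{LN} and Ng\^o \cite{N} also rest on pure perverse sheaves.

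In the proof below $\gamma$ does not vary. Besides the finiteness statement above, we use only the general formalism of $\ell$-adic cohomology and the localization theorem for $\mathbf{G}_{m}$. We place $\cl$ in a pencil of sheaves $K_{t}$, $t=(t_{1},t_{2})$, at $t=(-1,1)$. At $t=(1,0)$ and $t=(0,1)$ the theorem becomes the Thom isomorphism. A Hecke operator, linear in $t$, has commutator $t_{1}-t_{2}$ with the equivariant parameter. This forces the equivariant cohomology to be the same for all $t$ with $t_{1}\neq t_{2}$.

Several ingredients are borrowed. Equivariant localization was brought to this problem in \cite{GKM}, \cite{L2} and \cite{LN}. The vector bundles of rank $r$ below go back to \cite{KL} and \cite{LR}, and their Euler classes are used in \cite{LN}. Our curve is a two-component variant of the one in \cite{L1}. Weyl algebras of Hecke operators were constructed on Hilbert schemes of planar curves by Rennemo \cite{R}, following Nakajima and Grojnowski, and by Kivinen \cite{K} for reducible curves. Rennemo's purpose was already to replace the decomposition theorem. The device of presenting a Hecke correspondence as a zero locus in a projective bundle appears in \cite{Ne} and \cite{HMMS}. What seems to be new is the pencil $K_{t}$ and the use of the relation (\ref{weyl}) below.

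\section{Proof of the theorem}

Write $\xx=\xx_{\gamma}$, $Z=Z_{\gamma}$ and $Y=Z_{\gamma_{1}}\times Z_{\gamma_{2}}$. Tate twists are omitted until the last paragraph. Let $\tau\in T=\mathbf{G}_{m}$ act on $V_{1}\oplus V_{2}$ by $(\tau,1)$. The fixed lattices are the direct sums $M_{1}\oplus M_{2}$. As $T$ is connected and $\Lambda$ is discrete, $Z^{T}=Y$. We identify equivariant sheaves on a $T$-scheme $S$ with sheaves on the stack $[S/T]$. Put
$$
H_{T}^{\bullet}(\mathrm{pt})=\ql[u],\qquad H=H_{T}^{\bullet}(Y)=H^{\bullet}(Y)[u].
$$
The \emph{localization theorem} says that, for $S$ proper and $K$ an equivariant constructible sheaf, the restriction $H_{T}^{\bullet}(S,K)\to H_{T}^{\bullet}(S^{T},K)$ has finite dimensional kernel and cokernel. Indeed, the stabilizers on $S\smallsetminus S^{T}$ are finite, so a power of $u$ vanishes there. This power kills the third term of the long exact sequence, which is a finitely generated $\ql[u]$-module.

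\paragraph{A pencil of sheaves.}
For $M\in\xx$, let $b_{a}(M)=[\pr_{a}M:\co^{d_{a}}]\in\bz$ be the index of the projection of $M$ to $V_{a}$, and let $b=(b_{1},b_{2})$. Locally on $\xx$, and up to a constant, $b_{a}$ is the rank of a map of vector bundles. Hence $b_{a}(M)\geq b_{a}(M_{0})$ for $M$ near $M_{0}$. The function $b$ is invariant under $\co_{E}^{\times}$, and each element of $E^{\times}$ shifts it by a constant. So on any $k$-scheme $S$ locally of finite type with a map to $[Z/T]$, the function $b$ is defined \'etale locally, up to a constant.

For $t=(t_{1},t_{2})\in\bz^{2}$ and $n\in\mathbf{N}^{2}$, put $t^{n}=t_{1}^{n_{1}}t_{2}^{n_{2}}$, with $0^{0}=1$. Consider the \'etale sheaf on $S$ of $\bz$-valued functions $f$ on $k$-points such that, for every point $x_{0}$,
\begin{equation}\label{rule}
f(x)=t^{\,b(x)-b(x_{0})}f(x_{0})\quad\text{for all $x$ in an \'etale neighbourhood of $x_{0}$.}
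\end{equation}
The function $x\mapsto t^{\,b(x)-b(x_{0})}$ is a section near $x_{0}$, so evaluation identifies every stalk with $\bz$. Therefore these sheaves are compatible with pull-back, and they define a sheaf on $[Z/T]$. It is constructible, being constant on the level sets of $b$ in $\xx$. Let $K_{t}$ be the associated $\ql$-sheaf.

For $t=(-1,1)$, condition (\ref{rule}) on $\xx$ says that $(-1)^{b_{1}}f$ is locally constant. Since $\lambda\in\Lambda$ shifts $b_{1}$ by $-\sum_{i\in J_{1}}\lambda_{i}$, we have
$$
K_{(-1,1)}=\cl.
$$
On $\xx^{T}$ the function $b$ is locally constant. Thus $K_{t}|_{Y}=\ql$ for every $t$, and we have restriction maps
$$
\rho_{t}:H_{T}^{\bullet}(Z,K_{t})\to H.
$$

Let $N_{a}$ be the quotient by $\Lambda$ of the disjoint union of the level sets of $b_{a}$ in $\xx$, and let $\nu_{a}:N_{a}\to Z$ be the natural bijective morphism. Sending $M$ to $(M_{1},M_{2})=(\pr_{1}M,\,M\cap V_{2})$ defines $N_{1}\to Y$. A lattice in the fiber over $(M_{1},M_{2})$ is the graph of an $R$-linear map $M_{1}\to V_{2}/M_{2}$. So this fiber is
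$$
\ad(\gamma)^{-1}L_{1}/L_{1},\qquad\text{where } L_{1}=\Hom_{\co}(M_{1},M_{2})\subset\Hom_{F}(V_{1},V_{2}).
$$
It has dimension $r$, because the determinant of $\ad(\gamma)$ on $\Hom_{F}(V_{1},V_{2})$ is $\pm\mathrm{Res}(P_{1},P_{2})$. Thus $N_{1}$ is the kernel of the constant rank endomorphism $\ad(\gamma)$ of the vector bundle $\varep^{-r}L_{1}/L_{1}$ on $Y$. It is a vector bundle of rank $r$, on which $T$ acts with weight $-1$. Let
$$
e=c_{r}^{T}(N_{1})\in H
$$
be its equivariant Euler class. As a polynomial in $u$ it has leading term $\pm u^{r}$. Hence $e$ is not a zero divisor, and $H/eH$ is finite dimensional.

\begin{lem}\label{thom}
For $t=(0,1)$ and $t=(1,0)$, the map $\rho_{t}$ is injective with image $eH$.
\end{lem}

\begin{proof}
For $t=(0,1)$, condition (\ref{rule}) says that near $x_{0}$ the function $f$ is constant on the level set of $b_{1}$ through $x_{0}$, and zero on the other level sets. Hence $K_{(0,1)}=\nu_{1!}\ql$. As $Z$ is proper, $H_{T}^{\bullet}(Z,K_{(0,1)})$ is the compactly supported equivariant cohomology of $N_{1}$, and $\rho_{(0,1)}$ is restriction to the zero section. Under the Thom isomorphism this map is multiplication by $e$ on $H$.

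The same argument applies to $t=(1,0)$ and the bundle $N_{2}$, whose fibers are $\ad(\gamma)^{-1}L_{2}/L_{2}$ with $L_{2}=\Hom_{\co}(M_{2},M_{1})$. For the pairing $\mathrm{res}_{\varep=0}\,\mathrm{tr}(f_{1}f_{2})\,d\varep$, the lattice $L_{2}$ is the annihilator of $L_{1}$, and $\ad(\gamma)$ is skew-adjoint. So $\ad(\gamma)^{-1}L_{2}/L_{2}$ is dual to $L_{1}/\ad(\gamma)L_{1}\cong\ad(\gamma)^{-1}L_{1}/L_{1}$, equivariantly under $E^{\times}$. Thus $N_{2}\cong N_{1}^{\vee}$, and its Euler class is $(-1)^{r}e$.
\end{proof}

Theorem \ref{main} will follow at once from the next statement.

\begin{thm}\label{equivariant}
Whenever $t_{1}\neq t_{2}$, the map $\rho_{t}$ is injective with image $eH$.
\end{thm}

It will be convenient to change $\Lambda$. Let $\Lambda'=\Lambda'_{1}\times\Lambda'_{2}$, where $\Lambda'_{a}\subset F[\gamma_{a}]^{\times}$ is any subgroup that the valuations map isomorphically onto $\bz^{J_{a}}$.

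\begin{lem}\label{lattice}
The quotient $Z'=\Lambda'\backslash\xx$ is projective, and theorem \ref{equivariant} for $Z'$ implies theorem \ref{equivariant} for $Z$.
\end{lem}

\begin{proof}
For $n$ large, $\co_{E}^{\times}$ acts on $\xx$ through the connected algebraic group $G=(\co_{E}/\varep^{n})^{\times}$. All elements of $G(k)$ have finite order, as $k=\overline{\mathbf{F}}_{q}$. So for some $m\geq1$ the subgroups of $m$-th powers of $\Lambda$ and $\Lambda'$ act by the same automorphisms of $\xx$. Their common quotient $Z_{m}$ is a finite Galois covering of both $Z$ and $Z'$. In particular $Z'$ is projective, and everything above applies to it.

The groups $H_{T}^{\bullet}(Z,K_{t})$ and $H_{T}^{\bullet}(Z',K_{t})$ are the invariants of $\Lambda$ and of $\Lambda'$ in $H_{T}^{\bullet}(Z_{m},K_{t})$. The sheaf $K_{t}$ is $G$-equivariant and $G$ is connected, so $G$ acts trivially on this space. Hence the two spaces of invariants coincide. The same holds on the fixed loci. This identifies the maps $\rho_{t}$ for $Z$ and $Z'$, and with them the submodules $eH=\mathrm{Im}\,\rho_{(0,1)}$.
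\end{proof}

\paragraph{A Hecke correspondence.}
Fix an isomorphism of $E$-modules $V\cong E$, and choose distinct elements $c_{i}\in k$ for $i\in I$. Put $s_{a}=(c_{i}+z_{i})_{i\in J_{a}}$ and
$$
B=k[s_{1}]\times k[s_{2}]\subset\co_{E},\qquad g_{1}(\sigma)=(s_{1}-\sigma,\,1),\qquad g_{2}(\sigma)=(1,\,s_{2}-\sigma).
$$
By lemma \ref{lattice}, in proving theorem \ref{equivariant} \emph{we may and do take $\Lambda$ to be generated by the $g_{a}(c_{i})$, for $a=1,2$ and $i\in J_{a}$}. Let $w$ be a positive power of the product of these generators such that $w\co_{E}\subset R$. Then $\co_{E}$ is the $w$-adic completion of $B$.

The ring $A=B\cap R$ contains $wB$, and its $w$-adic completion is $R$. The curve $C^{\circ}=\spec A$ has normalization $\spec B=\mathbf{A}^{1}\sqcup\mathbf{A}^{1}$, and it is smooth outside the finite set $\Sigma=\{w=0\}$. Complete it to a proper curve $C$ by adding two smooth points $\infty_{1},\infty_{2}$, and put $U=C\smallsetminus\Sigma$.

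We have $w^{-m}B/w^{m}B=w^{-m}\co_{E}/w^{m}\co_{E}$ for all $m\geq 0$. Hence $M\mapsto\ka_{M}=M\cap B[1/w]$ is a bijection from $\xx(k)$ to the set of finitely generated $A$-submodules $\ka\subset B[1/w]$ with $\ka[1/w]=B[1/w]$. The same identification of Grassmannians shows that the $\ka_{M}$ form a coherent sheaf on $\xx\times C^{\circ}$, flat over $\xx$. It is equivariant under $\Lambda\times T$, which acts by units of $B[1/w]$. So it descends to a $T$-equivariant sheaf $\cf$ on $Z\times C^{\circ}$, invertible away from $\Sigma$.

Let $\ch^{\circ}=\bp(\cf)\to Z\times C^{\circ}$ be the scheme of invertible quotients of $\cf$. Its points are the inclusions of $A$-modules $\ka'\subset\ka_{M}$ of colength one, modulo $\Lambda$. Away from $\Sigma$ the map to $Z\times C^{\circ}$ is an isomorphism. We can therefore glue $\ch^{\circ}$ and $Z\times U$ into a $T$-scheme $\ch$, proper over $Z\times C$. Let $\pi:\ch\to Z$ be the projection, and let $\pi_{W}$ be its restriction to the part $\ch_{W}$ lying over an open subset $W\subset C$.

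The map $\pi$ need not be flat. We can still integrate along it, because the singularities of $C$ are planar.

\begin{lem}\label{trace}
On $[Z/T]$, the trace $R\pi_{U!}\ql\to\ql[-2]$ of the smooth curve $Z\times U\to Z$ extends to a morphism $\mathrm{Tr}:R\pi_{*}\ql\to\ql[-2]$.
\end{lem}

\begin{proof}
As $A$ is dense in $R$, there is $y\in A$ with $yR=\varep R$. It is non-constant on both lines, so $A$ is free of some finite rank $n$ over $k[y]$. Every local factor of $A/yA$ has the form $k[x]/(x^{m})$. At $\Sigma$ this holds because $\gamma$ generates $R/\varep R$, and elsewhere because $C$ is smooth. As $k$ is infinite, the algebra $A/yA$ is generated by one element. By Nakayama's lemma, a lift $x\in A$ of this element generates $A$ over an open neighbourhood $\Delta$ of $0$ in $\spec k[y]$. The open set $W=y^{-1}(\Delta)$ contains $\Sigma$.

The sheaf $\cv=y_{*}\cf$ on $Z\times\Delta$ is flat over $Z$ and torsion free on the fibers, so it is a vector bundle of rank $n$. An invertible quotient of $\cv$ comes from one of $\cf$ exactly when its kernel is stable under $x$. Thus, if $\mathcal{S}$ is the universal hyperplane on $\bp(\cv)$, then $\ch_{W}$ is the zero scheme of
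$$
\mathcal{S}\hookrightarrow\cv\xrightarrow{\ x\ }\cv\to\co_{\bp(\cv)}(1).
$$
This is an invariant section of an equivariant vector bundle of rank $n-1$. The pull-back of the Thom class is a class of degree $2n-2$ supported on $\ch_{W}$, that is, a morphism $(\ql)_{\ch_{W}}\to(\ql)_{\bp(\cv)}[2n-2]$. Now $\bp(\cv)\to Z$ is smooth of relative dimension $n$. Composing with its trace, we obtain
$$
R\pi_{W!}\ql\to\ql[-2].
$$

On $R\pi_{U\cap W!}\ql$ this agrees with the trace of the smooth curve. Indeed, that complex lives in degrees $\leq2$, so the equality can be checked on the stalks of its second cohomology sheaf. Over a point of $Z$, the part $U\cap W$ of the zero scheme is smooth of codimension $n-1$. The section is therefore transversal there, and the Thom class pulls back to the cycle class, which is compatible with traces. The Mayer--Vietoris triangle
$$
R\pi_{U\cap W!}\ql\to R\pi_{U!}\ql\oplus R\pi_{W!}\ql\to R\pi_{*}\ql\xrightarrow{+1}
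$$
now gives a common extension of the two morphisms.
\end{proof}

The second projection of the correspondence should send $\ka'\subset\ka_{M}$ to the class of $\ka'$. It extends over $\infty_{1}$ and $\infty_{2}$ only modulo $T$, and this is the source of the commutation relation.

\begin{lem}\label{second}
After replacing $\ch$ by a $T$-scheme finite and universally homeomorphic to it, unchanged over $U$, there are a morphism $\pi':[\ch/T]\to[Z/T]$ and maps $\phi_{t}:\pi'^{*}K_{t}\to\pi^{*}K_{t}$ with the following properties.
\begin{enumerate}[nosep,label=\textup{(\roman*)}]
\item For a suitable choice of the sign of $u$, we have $\pi'^{*}u=\pi^{*}u+[\infty_{1}]-[\infty_{2}]$.
\item Over $\infty_{a}$, we have $\pi'=\pi$ and $\phi_{t}=t_{a}$.
\item The fixed locus $\ch^{T}$ is a disjoint union of closed subsets $\ch_{1},\ch_{2}$. Both $\pi$ and $\pi'$ send $[\ch_{a}/T]$ to $[Y/T]$, and $\phi_{t}$ is multiplication by $t_{a}$ on the constant sheaf there.
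\end{enumerate}
\end{lem}

Such a replacement does not affect \'etale sheaves, so lemma \ref{trace} remains valid.

\begin{proof}
Let $\widetilde{\ch}$ be the reduced pull-back of $\ch^{\circ}$ to $\spec B$. A point of it is an inclusion $\ka'\subset\ka_{M}$, together with a point $\sigma$, say of the $a$-th line, above the support of $\ka_{M}/\ka'$. Then $\ka'[1/w]=g_{a}(\sigma)B[1/w]$, so there is a unique lattice $M'$ with
\begin{equation}\label{modify}
\ka_{M'}=g_{a}(\sigma)^{-1}\ka'.
\end{equation}
This formula works in families. The module $\ka'$ is the kernel of a surjection of flat modules, so it is flat, with torsion free fibers. Hence, locally on the base and for $m$ large, $g_{a}(\sigma)^{-1}\ka'/w^{m}B$ is a subbundle of the constant bundle $w^{-m}B/w^{m}B$. We get a $T$-equivariant morphism $\psi:\widetilde{\ch}\to Z$.

The finite surjection $\widetilde{\ch}\to\ch^{\circ}$ is an isomorphism away from $\Sigma$. Above $\Sigma$ we have $g_{a}(\sigma)\in\Lambda$, so $\psi$ is constant on its fibers. The image of $\widetilde{\ch}$ in $\ch^{\circ}\times Z$ is therefore finite over $\ch^{\circ}$ and bijective on $k$-points, hence universally homeomorphic to $\ch^{\circ}$. Replace $\ch^{\circ}$ by this image. Now $\psi$ is defined on $\ch^{\circ}$.

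For $\sigma\in U$ on the $a$-th line, (\ref{modify}) reads $M'=g_{a}(\sigma)^{-1}M$. Define
$$
\psi_{1}(M,\sigma)=(1-s_{1}/\sigma,\,1)^{-1}M,\qquad \psi_{2}(M,\sigma)=(1,\,1-s_{2}/\sigma)^{-1}M.
$$
The map $\psi_{a}$ is regular and $T$-equivariant for $\sigma$ near $\infty_{a}$, and it is the identity of $Z$ at $\sigma=\infty_{a}$. As scalars act trivially on $\xx$, we have $\psi_{1}=(-\sigma)\cdot\psi$ and $\psi_{2}=(-\sigma)^{-1}\cdot\psi$ for the action of $T$. So $\psi,\psi_{1},\psi_{2}$ glue to a morphism of stacks $\pi'$. The pull-backs of the tautological line bundle by $\pi'$ and by $\pi$ differ by the line bundle on $C$ with transition functions $-\sigma$ at $\infty_{1}$ and $(-\sigma)^{-1}$ at $\infty_{2}$. This is $\co_{C}(\infty_{1}-\infty_{2})^{\pm1}$, which proves (i).

Let $\delta_{1},\delta_{2}$ be the standard basis of $\bz^{2}$. Define $\beta:\ch(k)\to\mathbf{N}^{2}$ by
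$$
\beta(\ka'\subset\ka_{M})=\big(\dim_{k}\pr_{1}\ka_{M}/\pr_{1}\ka',\ \dim_{k}\pr_{2}\ka_{M}/\pr_{2}\ka'\big),
$$
and by $\beta=\delta_{a}$ over $\infty_{a}$. We claim that $\beta+b\circ\pi'-b\circ\pi$ is locally constant, for any local determinations of $b$. Over the $a$-th component of $U$ this holds because $\beta=\delta_{a}$ and $b$ is invariant under $\co_{E}^{\times}$. On $\widetilde{\ch}$, formula (\ref{modify}) gives $b(M')=b(M)-\beta+\delta_{a}$, since division by $s_{a}-\sigma$ raises by $1$ the index of any subspace of $k(s_{a})$ commensurable with $k[s_{a}]$. Local constancy descends along the finite surjection $\widetilde{\ch}\to\ch^{\circ}$, so the claim follows.

Thus, for $h$ near $h_{0}$ in $\ch$,
$$
t^{\beta(h)}\,t^{\,b(\pi'h)-b(\pi'h_{0})}=t^{\,b(\pi h)-b(\pi h_{0})}\,t^{\beta(h_{0})},
$$
all exponents being non-negative. By (\ref{rule}), the rule $f\mapsto t^{\beta}f$ defines a map $\phi_{t}:\pi'^{*}K_{t}\to\pi^{*}K_{t}$. It satisfies (ii).

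At a fixed point of $\ch^{\circ}$, both $\ka_{M}$ and $\ka'$ are the direct sums of their two projections. So $M$ and $M'$ are fixed, and $\beta$ equals $\delta_{1}$ or $\delta_{2}$. The same conclusions hold at the fixed points over $\infty_{a}$. By the claim, $\beta$ is locally constant on $\ch^{T}$, and (iii) holds with $\ch_{a}=\{h\in\ch^{T}\mid\beta(h)=\delta_{a}\}$.
\end{proof}

\begin{proof}[Proof of theorem \ref{equivariant}]
For any equivariant constructible sheaf $K$ on $Z$, the morphism $\mathrm{Tr}$ gives a map
$$
{\textstyle\int}:\ H_{T}^{\bullet}(\ch,\pi^{*}K)=H_{T}^{\bullet}(Z,K\otimes R\pi_{*}\ql)\to H_{T}^{\bullet-2}(Z,K).
$$
It is functorial in $K$, and it is $\ql[u]$-linear when $u$ acts on the source by $\pi^{*}u$. The class $[\infty_{a}]$ is the cycle class of a section of $Z\times U\to Z$, so lemma \ref{trace} gives $\int[\infty_{a}]\cup\xi=\xi|_{Z\times\infty_{a}}$. Define the Hecke operator on $H_{T}^{\bullet}(Z,K_{t})$ by
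$$
\partial_{t}\alpha={\textstyle\int}\,\phi_{t}(\pi'^{*}\alpha).
$$
Properties (i) and (ii) of lemma \ref{second} give
\begin{equation}\label{weyl}
\partial_{t}u-u\partial_{t}=t_{1}-t_{2}.
\end{equation}

Next we restrict to $Y$. The localization theorem for $\pi^{-1}(Y)$ gives
$$
H_{T}^{\bullet}(\pi^{-1}(Y))[u^{-1}]=H_{T}^{\bullet}(\ch_{1})[u^{-1}]\oplus H_{T}^{\bullet}(\ch_{2})[u^{-1}].
$$
Taking $K=(\ql)_{Y}$ in the definition of $\int$, let $D_{a}$ be the composite
$$
D_{a}:\ H\xrightarrow{\ \pi'^{*}\ }H_{T}^{\bullet}(\ch_{a})\to H_{T}^{\bullet}(\pi^{-1}(Y))[u^{-1}]\xrightarrow{\ \int\ }H[u^{-1}].
$$
These two $\ql$-linear maps do not depend on $t$. Property (iii) and the functoriality of $\int$ for $K_{t}\to(\ql)_{Y}$ give
\begin{equation}\label{linear}
\rho_{t}\,\partial_{t}=(t_{1}D_{1}+t_{2}D_{2})\,\rho_{t}.
\end{equation}

Apply (\ref{weyl}) and (\ref{linear}) with $t=(1,0)$ and $t=(0,1)$. By lemma \ref{thom}, both $D_{1}$ and $D_{2}$ preserve $eH$, and on it $[D_{1},u]=1$ and $[D_{2},u]=-1$.

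Now let $t_{1}\neq t_{2}$, and put $D=t_{1}D_{1}+t_{2}D_{2}$ and $Q=\mathrm{Im}\,\rho_{t}$. We have just seen that $D$ preserves $eH$, with $[D,u]=t_{1}-t_{2}$ there. By (\ref{weyl}) and (\ref{linear}) the same is true on $Q$, and $\partial_{t}$ preserves $\mathrm{Ker}\,\rho_{t}$. So each of the spaces
$$
\mathrm{Ker}\,\rho_{t}\qquad\text{and}\qquad (Q+eH)/(Q\cap eH)
$$
carries two endomorphisms whose commutator is the non-zero scalar $t_{1}-t_{2}$. Both spaces are finite dimensional, by the localization theorem and because $H/eH$ is. A commutator has trace zero, so both spaces vanish.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
We return to the original $\Lambda$ and restore the Tate twists, so that $e\in H_{T}^{2r}(Y,\ql(r))$. Theorem \ref{equivariant} for $t=(-1,1)$ gives an isomorphism of graded $\ql[u]$-modules
$$
H_{T}^{\bullet-2r}(Y,\ql)(-r)\xrightarrow{\ \sim\ }H_{T}^{\bullet}(Z,\cl),\qquad \alpha\mapsto\rho_{(-1,1)}^{-1}(e\cup\alpha).
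$$
Multiplication by $u$ is injective on the left side, hence on both. The Gysin sequences of the $T$-torsors $Y\to[Y/T]$ and $Z\to[Z/T]$ then identify the quotients by $u$ with ordinary cohomology. We obtain
$$
H^{\bullet-2r}(Y,\ql)(-r)\xrightarrow{\ \sim\ }H^{\bullet}(Z,\cl).
$$
Explicitly, one multiplies a class by $e$, takes the unique equivariant extension to $Z$ with coefficients in $\cl$, and forgets the equivariance. This description involves only the action of $T$, the bundle $N_{1}$ and the natural trivialization of $\cl|_{Y}$. It is independent of the curve $C$ and of every other choice made in the proof. These three data are defined over $\fq$ whenever $\gamma$ and $\Lambda$ are, and the isomorphism then commutes with Frobenius.
\end{proof}

\begin{thebibliography}{HMMS}

\bibitem[C1]{C1} Z. Chen, \textit{A decomposition theorem for the affine Springer fibers}, arXiv:2404.08225.

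\bibitem[C2]{C2} Z. Chen, \textit{On the geometric fundamental lemma of Kottwitz}, arXiv preprint, October 2024.

\bibitem[GKM]{GKM} M. Goresky, R. Kottwitz, R. MacPherson, \textit{Homology of affine Springer fibers in the unramified case}, Duke Math. J. 121 (2004), 509--561.

\bibitem[HMMS]{HMMS} T. Hausel, A. Mellit, A. Minets, O. Schiffmann, \textit{$P=W$ via $\mathcal{H}_{2}$}, arXiv:2209.05429.

\bibitem[KL]{KL} D. Kazhdan, G. Lusztig, \textit{Fixed point varieties on affine flag manifolds}, Israel J. Math. 62 (1988), 129--168.

\bibitem[K]{K} O. Kivinen, \textit{Homology of Hilbert schemes of reducible locally planar curves}, arXiv:1711.06444.

\bibitem[L1]{L1} G. Laumon, \textit{Fibres de Springer et jacobiennes compactifi\'ees}, in Algebraic geometry and number theory, Progr. Math. 253 (2006), 515--563. Numbering as in arXiv:math/0204109.

\bibitem[L2]{L2} G. Laumon, \textit{Sur le lemme fondamental pour les groupes unitaires}, arXiv:math/0212245.

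\bibitem[LN]{LN} G. Laumon, B. C. Ng\^o, \textit{Le lemme fondamental pour les groupes unitaires}, Ann. of Math. 168 (2008), 477--573.

\bibitem[LR]{LR} G. Laumon, M. Rapoport, \textit{A geometric approach to the fundamental lemma for unitary groups}, arXiv:alg-geom/9711021.

\bibitem[Ne]{Ne} A. Negu\c{t}, \textit{Shuffle algebras associated to surfaces}, Selecta Math. 25 (2019).

\bibitem[N]{N} B. C. Ng\^o, \textit{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IHES 111 (2010), 1--169.

\bibitem[R]{R} J. V. Rennemo, \textit{Homology of Hilbert schemes of points on a locally planar curve}, arXiv:1308.4104.

\end{thebibliography}

\end{document}
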